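\documentclass{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{step}{Step}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CAT}{\mathsf{CAT}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Kl}{K^{(\lambda)}}
\DeclareMathOperator{\cd}{\mathsf{cd}}

\title[Subgroups of word hyperbolic groups in dimensions $2$ and $3$]{Subgroups of word hyperbolic groups in dimensions $2$ and $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a group of type $FP_2$ over an arbitrary ring is hyperbolic if it coarsely embeds in a hyperbolic group of rational cohomological dimension $2$. We then prove that the hypothesis on dimension can be neither raised nor moved to the subgroup: there is a hyperbolic group with a finite $3$-dimensional classifying space that contains, as a non-hyperbolic subgroup, the fundamental group of a finite non-positively curved square complex. In particular, Gromov's flat closing problem has a negative answer for square complexes.
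\end{abstract}

\maketitle

\section{Introduction}

All rings below are unital and non-zero, and $\cd_R$ denotes cohomological dimension over $R$. A group is of type $FP_2(R)$ if its trivial module $R$ has a projective resolution that is finitely generated in degrees at most $2$, and it is of type $F$ if it has a finite classifying space. Extending work of Gersten~\cite{Ge96}, Arora and Mart\'inez-Pedroza~\cite{AM21} proved that finitely presented subgroups of a hyperbolic group $G$ with $\cd_\Q(G)\le 2$ are hyperbolic. We strengthen this theorem and determine the dimensions in which a theorem of its kind can hold. The first result is the following.

\begin{theorem}\label{thm:positive}
Let $R$ be a ring and let $G$ be a hyperbolic group with $\cd_\Q(G)\le 2$ or $\cd_R(G)\le 2$. If a group $H$ of type $FP_2(R)$ coarsely embeds in $G$, then $H$ is hyperbolic.
\end{theorem}

Besides~\cite{AM21}, two cases were known.
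\begin{itemize}
\item $H$ is a subgroup and $\cd_R(G)\le2$. This is due to Gersten~\cite{Ge96} for $R=\Z$, to Petrosyan and Vankov~\cite{PV22} for $R=\Q$, and to Bader, Kropholler and Vankov~\cite{BKV25} in general.
\item $H$ is finitely presented and $G$ has geometric dimension $2$. This is due to Kropholler and Pengitore~\cite[Theorem 4.3]{KP20}.
\end{itemize}
Theorem~\ref{thm:positive} goes further even for subgroups, since the two rings may differ. For example, it applies to subgroups of type $FP_2(\mathbb F_2)$ of the groups of Bestvina and Mess~\cite{BM91}, which have dimension $2$ over $\Q$ and $3$ over $\mathbb F_2$.

One would like to assume only that the \emph{subgroup} has dimension $2$. Failing that, one would like to allow $G$ to have dimension $3$ when $H$ is of type $F$. Neither possibility is excluded by Brady's subgroups~\cite{Br99}, which are not of type $F$, or by the subgroups of type $F$ found by Italiano, Martelli and Migliorini~\cite{IMM23}, which have dimension $4$ inside groups of dimension $5$. Our main result disproves both statements.

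\begin{theorem}\label{thm:main}
There is a finite connected non-positively curved square complex whose fundamental group $H$ is not hyperbolic, and an ascending HNN extension $G$ of $H$ that is hyperbolic and has a finite $3$-dimensional classifying space.
\end{theorem}

\begin{corollary}\label{cor:dimensions}
Let $1\le m\le n$. There is a hyperbolic group of integral cohomological dimension $n$ containing a non-hyperbolic subgroup of type $F$ and integral cohomological dimension $m$ if and only if $m\ge2$ and $n\ge3$.
\end{corollary}

Indeed, groups of dimension $1$ are free, and Theorem~\ref{thm:positive} excludes $n\le2$. For the converse take $H*\Gamma_m\le G*\Gamma_m*\Gamma_n$, where $\Gamma_j$ is the fundamental group of a closed hyperbolic $j$-manifold.

A hyperbolic group contains no Baumslag--Solitar group, so Theorem~\ref{thm:main} also gives the following.

\begin{corollary}\label{cor:flat}
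There is a finite non-positively curved square complex whose fundamental group is not hyperbolic and contains neither $\Z^2$ nor any other Baumslag--Solitar group.
\end{corollary}

This answers the $2$-dimensional case of~\cite[Q 1.1]{Be04}; see also~\cite{GKL25}, where the question for groups of dimension $2$ is recorded as open. Gromov's flat closing problem asks whether a non-hyperbolic $\CAT(0)$ group must contain $\Z^2$. Martelli~\cite{Ma25} answered it negatively with a $4$-dimensional space. To our knowledge no example was known in lower dimension.

\subsection*{Expanding maps and the Proof of Theorem~\ref{thm:main}}

Fix an integer $\lambda\ge2$. A square complex $K$ has \emph{positions} if it comes with a combinatorial map to the torus $\R^2/\lambda\Z^2$ tiled by unit squares. Its edges are then horizontal or vertical, and each square is identified with $[0,1]^2$. Let $\Kl$ be the subdivision in which each square becomes the grid $[0,\lambda]^2$. Reduction modulo $\lambda$ gives positions to $\Kl$. An \emph{elevation} of a local isometry $f\colon\Kl\to K$ of non-positively curved complexes is a lift of $f$ to universal covers of components, taken up to deck transformations of the source. It is an embedding with convex image. Most of the article is spent on the next statement.

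\begin{theorem}\label{thm:complex}
For $\lambda=1200$ there are a finite non-positively curved square complex $K$ with positions, containing at least one square, and a position-preserving combinatorial map $f\colon \Kl\to K$ with the following properties.
\begin{enumerate}
\item[(a)] The map $f$ is a local isometry, and distinct squares $s$ give distinct maps $f(s)\colon[0,\lambda]^2\to K$.
\item[(b)] Every combinatorial immersion of the square grid $\R^2$ in $K$ has the form $f\circ\Phi'$, where $\Phi'$ is a combinatorial immersion of a grid $\lambda$ times coarser.
\item[(c)] There is $D$ such that, for distinct elevations $E,E'$ with the same target, a combinatorial geodesic in $E$ is crossed by at most $D$ of the hyperplanes that cross $E'$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:torus}
If $K$ and $f$ are as in Theorem~\ref{thm:complex}, then each component of the mapping torus of $f$ has hyperbolic fundamental group.
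\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $s$ be a square of $K$. Some component $K_0$ contains $f^m(s)$ for infinitely many $m$. Its universal cover contains convex flat squares of side $\lambda^m$ for these $m$, so $H=\pi_1K_0$ is not hyperbolic. Let $n\ge1$ be minimal with $f^n(K_0)\subset K_0$. The component of the mapping torus containing $K_0$ is a graph of aspherical spaces with $\pi_1$-injective attaching maps. Hence it is a finite aspherical $3$-complex, and its fundamental group $G$ is the ascending HNN extension of $H$ along $f^n_*$. By Proposition~\ref{prop:torus}, $G$ is hyperbolic.
\end{proof}

The use of aperiodic tilings against flat closing has a predecessor in the deterministic tile sets of Kari and Papasoglu~\cite{KP99}. An obstacle is that a plane in a square complex may fold back along a line, so it need not be a tiling by the given tiles. Our complex simulates itself, an idea taken from the fixed-point tile sets of Durand, Romashchenko and Shen~\cite{DRS12}. We control the folds with a cover whose nerve has no induced $4$-cycle, in the spirit of the no-square criterion for hyperbolicity of right-angled Coxeter groups. Proposition~\ref{prop:torus} is modelled on the combination theorem of Bestvina and Feighn~\cite{BF92}, which does not apply here because the vertex spaces are not hyperbolic.

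The subgroup $H$ is not normal, since $f^n_*$ multiplies translation lengths by $\lambda^n$. We do not know the answer to the following question.

\begin{question}
Is there a hyperbolic group $N\rtimes\Z$ of cohomological dimension $3$ with $N$ of type $F$ and not hyperbolic?
\end{question}

\subsection*{Organization} Theorem~\ref{thm:positive} is proved in Section~\ref{sec:coarse} and Proposition~\ref{prop:torus} in Section~\ref{sec:torus}. Section~\ref{sec:types} builds a hierarchy of patterns in the plane. Section~\ref{sec:complex} turns it into the complex of Theorem~\ref{thm:complex}.

\section{Coarse Embeddings, Linear Fillings}\label{sec:coarse}

A map $\varphi$ between finitely generated groups is a \emph{coarse embedding} if $d(\varphi x,\varphi y)$ is bounded above and below by functions of $d(x,y)$ that tend to infinity. For a cellular chain $c$, let $|c|$ be the number of cells in its support.

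\begin{theorem}[\cite{KK21}, \cite{BKV25}]\label{thm:char}
Let $\Bbbk$ be a ring and let a group act freely and cocompactly on a connected $2$-complex $X$ with $H_1(X;\Bbbk)=0$. The group is hyperbolic if and only if there is $C$ such that every $z\in Z_1(X;\Bbbk)$ bounds a chain $c\in C_2(X;\Bbbk)$ with $|c|\le C|z|$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
Choose $\Bbbk\in\{R,\Q\}$ with $\cd_\Bbbk(G)\le2$, and let $X$ be the Cayley complex of a finite presentation of $G$. The group $H$ is finitely generated. Let $\Gamma$ be a Cayley graph of $H$, and let $Y_r$ be obtained by attaching a disc along each based closed path of length at most $r$. As $Z_1(\Gamma;R)$ is finitely generated over $RH$, we can fix $r$ with $H_1(Y_r;R)=0$. Extend the coarse embedding to a map $\varphi\colon\Gamma\to X^{(1)}$ that sends edges to paths of bounded length.

The module $Z_1(X;\Bbbk)$ is projective, so $\partial\colon C_2(X;\Bbbk)\to Z_1(X;\Bbbk)$ has a $\Bbbk G$-linear section $s$. The map $s\partial$ is given by a finite matrix over $\Bbbk G$, so it multiplies the size of supports by a bounded factor. By Theorem~\ref{thm:char} there is $C$ with $|s(z)|\le C|z|$ for all $z$.

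Closed paths of bounded length in $X$ fall into finitely many orbits. Hence there is a subcomplex $N\supset\varphi(\Gamma)$, within bounded distance of $\varphi(\Gamma)$, that supports $s(\varphi_*\partial\sigma)$ for every $2$-cell $\sigma$ of $Y_r$.

We claim that $N$ supports $s(\varphi_*z)$ for every $z\in Z_1(\Gamma;\Bbbk)$. If $\Bbbk=R$, this follows from $H_1(Y_r;R)=0$. If $\Bbbk=\Q$, let $m$ clear the denominators of the matrix $s\partial$, and fix a $2$-cell outside $N$. Integral cycles in $X$ bound integral chains, so the coefficient of this cell in $m\,s(\varphi_*z)$ defines a homomorphism $H_1(Y_r;\Z)\to\Z$. If it were non-zero, then $H_1(Y_r;R)=H_1(Y_r;\Z)\otimes R$ would surject onto $R$. So it vanishes, and the claim follows by linearity.

Choose a coarse inverse $\psi\colon N^{(1)}\to\Gamma$ of $\varphi$ that sends edges to paths of bounded length. For large $r'$, it extends to a cellular map $N\to Y_{r'}$, and $\psi\varphi$ is homotopic to the inclusion $\Gamma\to Y_{r'}$ by a homotopy using a bounded number of $2$-cells for each edge. Adding the track of $z$ under this homotopy to $\psi_*s(\varphi_*z)$ gives a filling of $z$ in $Y_{r'}$ of size $O(|z|)$. Now Theorem~\ref{thm:char} shows that $H$ is hyperbolic.
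\end{proof}

\section{Hyperbolic Mapping Tori}\label{sec:torus}

We use the basic theory of hyperplanes, disc diagrams and dual curves, for which see~\cite{Wi21}. We also use Gromov's theorem that a finitely presented group with Dehn function $o(\ell^2)$ is hyperbolic; see~\cite{Bo95} for a proof.

\setcounter{step}{0}
\begin{proof}[Proof of Proposition~\ref{prop:torus}]
The universal cover $Y$ of a component of the mapping torus is a tree of spaces. Its vertex spaces are universal covers of components of $K$. Each vertex space $X$ is the bottom of exactly one \emph{slab} $X\times[0,1]$, whose top is an elevation of $f$ in a vertex space $X^+$. Distinct slabs give distinct elevations. Assign heights so that $X^+$ is one higher than $X$, and call the edges $v\times[0,1]$ \emph{rungs}.

\begin{step}
There is $C$ such that a closed edge path $\gamma$ of length $\ell$ in $Y$ can be reduced, using at most $C\ell$ two-cells, to closed paths in vertex spaces of total length at most $C\ell$.
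\end{step}

Regard $\gamma$ as the boundary of a disc. Pair off its rungs by disjoint chords, so that paired rungs lie in the same slab and are traversed in opposite directions. This is possible because $\gamma$ projects to a closed path in a tree. Each complementary region belongs to the vertex space containing its boundary arcs. A chord separates a region belonging to some $X$ from a region belonging to $X^+$, and we call it a \emph{lower chord} of the latter.

Choose the pairing that maximizes the sum of the heights of the regions. Then the lower chords of a region lie in distinct slabs. Otherwise we could pair the four rungs of two such chords in the other way. This splits the region and merges two regions below it, which raises the sum by one.

For each chord, join the bottoms of its rungs by a combinatorial geodesic $\alpha$. The image of $\alpha$ in the top of the slab is a geodesic of length $\lambda|\alpha|$, and $\alpha\times[0,1]$ consists of $|\alpha|$ two-cells. Each region now gives a closed path in its vertex space. This path consists of arcs of $\gamma$, of geodesics $\alpha$, and of images of geodesics $\alpha$, which we call \emph{long sides}. Let $S=\sum|\alpha|$.

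Take a disc diagram for the path of a region with $n$ long sides. No dual curve has both ends on one long side. By (c), at most $D$ dual curves join two given long sides. The dual curves through horizontal edges are pairwise disjoint, so the pairs of long sides that they join are the edges of an outerplanar simple graph, and number at most $2n$. The same holds for vertical edges. Thus all but $8Dn$ edges of the long sides are joined by dual curves to distinct edges outside the long sides. There are at most $\ell/2$ chords, so summing over the regions gives
\[ \lambda S\le \ell+S+4D\ell .\]
Hence $S\le(1+4D)\ell$, and the closed paths have total length at most $\ell+(\lambda+1)S$.

\begin{step}
For each $m$ there is $C_m$ such that a closed path of length $\ell$ in a vertex space $X$ has area at most $C_m\ell+4\ell^2/\lambda^m$ in $Y$.
\end{step}

Put $t=\lambda^m$. An \emph{$m$-patch} is a $t\times t$ grid mapped to $K$ as $f^m(s)$ for some square $s$. By (b), every immersed plane is a union of $m$-patches. By compactness there is $r$ such that the central square of any immersed $(2r+1)\times(2r+1)$ grid lies in an $m$-patch inside that grid.

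We may assume that the path is simple. A minimal diagram $\Delta\to X$ for it is a reduced topological disc of area at most $\ell^2$. Let $n(v)$ be the number of corners at a vertex $v$ of $\Delta$, so that $n(v)\ge4$ in the interior. Call $v$ \emph{singular} if it is on $\partial\Delta$ or $n(v)>4$. Euler's formula gives
\[ \sum_{v\notin\partial\Delta}(n(v)-4)+\sum_{v\in\partial\Delta}n(v)=2\ell-4,\]
so there are at most $10\ell$ corners at singular vertices.

Grow a grid around a square of $\Delta$, one layer at a time, until it has side $2r+1$ or reaches a singular vertex. In the first case the grid is immersed in $K$, because $\Delta$ is reduced, so the square lies in an $m$-patch in $\Delta$. In the second case the square is determined by a corner at a singular vertex and by a displacement of size at most $r$. Therefore all but $C_m\ell$ squares lie in $m$-patches.

The $m$-patches are embedded in $\Delta$, since they embed in $X$. Two of them that share a square coincide. Indeed, the position of the square tells where it lies in a $1$-patch, so the two $1$-patches through it coincide. By (a) they come from the same square of $K$, whose position tells where they lie in a $2$-patch, and so on. Thus there are at most $\ell^2/t^2$ patches. The boundary of $f^m(s)$ can be filled in $Y$ by $s$ and by the $4(1+\lambda+\dots+\lambda^{m-1})$ two-cells swept out by $\partial s$, hence by at most $4t$ cells. Replacing each patch by this filling proves Step 2.

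By the two steps, the Dehn function $\delta$ of $Y$ satisfies $\limsup\delta(\ell)/\ell^2\le4C^2/\lambda^m$ for every $m$. So $\delta(\ell)=o(\ell^2)$.
\end{proof}

\section{Definition of the Types}\label{sec:types}

Here is the plan. A vertex of $K$ will store a finite description of its surroundings in a hierarchy of grids, called its type. It will also store the types of some of its ancestors, in a fixed finite set of memory slots. Subdividing adds ancestors, so some entries must be erased. We erase on small rectangles, so that each entry survives somewhere in each subdivided square. This section decides which entries are stored at which places. Their values play no role until Section~\ref{sec:complex}.

\subsection*{The wall}
Let $\lambda=1200$ and give the plane the sup metric. The \emph{side lines} are the horizontal and vertical lines through the points of $\lambda\Z^2$.

Cut $[-1,1]\times\R$ into the \emph{column tiles} $[-1,1]\times[2r,2r+2]$, for $r\in\Z$. Cut $[1,99]\times\R$ into the rows $[1,99]\times[2r-1,2r+1]$. Cut the $r$-th row into \emph{row tiles}, at the odd abscissae if $r$ is even and at the even abscissae if $r$ is odd. Repeat horizontally with period $100$ and dilate by $12$. The resulting tiling is $\lambda\Z^2$-periodic.

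A \emph{brick} is the closed $4$-neighbourhood of a tile. The sides of a brick have length at most $32$, and they lie on lines of the grid $4\Z^2$ that are not side lines. Two bricks meet, or a brick meets a side line, exactly when the same holds for the tiles.

\begin{lemma}\label{lem:wall}
Let $A'$ and $B'$ be bricks, let $A$ be a brick or a vertical side line, and let $B$ be a brick or a horizontal side line. If each of $A,A'$ meets each of $B,B'$, then $A$ meets $A'$ or $B$ meets $B'$.
\end{lemma}

\begin{proof}
Pass to tiles and suppose that $A\cap A'=B\cap B'=\emptyset$. A vertical side line meets the tiles of one column. A horizontal side line runs along the middle of an even row and between two column tiles. In both cases, if a tile misses the line, then its neighbours that meet the line meet one another. This excludes the case that exactly one of $A,B$ is a line. If both are lines, then $B'$ is a column tile missing $B$ and $A'$ is a row tile meeting $B$, and such tiles are disjoint.

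So the four tiles form an induced $4$-cycle. The row tiles between two columns are part of an ordinary brick wall. Its intersection graph is the triangular lattice, which has no induced $4$-cycle. Hence the cycle contains a column tile $c$. Let $T,T'$ be its neighbours in the cycle and $T''$ the opposite tile.

If $T$ and $T'$ are row tiles, they lie on opposite sides of the column, because they are disjoint. Then $T''$ is in the column, and $T$ meets two disjoint column tiles, which is impossible. So we may assume, before the dilation, that $c=[-1,1]\times[2r,2r+2]$ and that $T$ is the column tile just below it. Then $T'$ lies at heights $\ge2r+1$ and $T''$ at heights $\le 2r-1$, so they do not meet.
\end{proof}

\subsection*{Variables}
For $k\ge0$, the grid of \emph{level $k$} has vertex set $\lambda^{-k}\Z^2$. We describe objects of level $k$ in coordinates multiplied by $\lambda^k$, and we regard vertices of different levels as different. The \emph{position} and the \emph{parity} of a vertex are its coordinates modulo $\lambda$ and modulo $2$. Its \emph{block} is the closed square of radius $1$ around it, which contains nine vertices. For $k\ge1$ we use the following objects, in level $k$ coordinates.
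\begin{itemize}
\item The bricks of level $k$. The \emph{anchor} of a brick is a vertex of level $k-1$ nearest to its centre, chosen periodically. A brick lies within distance $616$ of its anchor.
\item The set $\Pi(w)$ of \emph{parents} of a vertex $w$ of level $k$. These are the vertices of level $k-1$ at distance less than $800$ from $w$. They are the vertices of a cell, whose shape depends only on the position of $w$. Vertices of level $0$ have no parents.
\item The open square $Q_y$ of radius $900$ around a vertex $y$ of level $k-1$. It contains the block of $w$ whenever $y\in\Pi(w)$.
\end{itemize}

Let $\nu$ be the number of $\lambda\Z^2$-orbits of bricks. Give each orbit its own ordered \emph{palette} of $\mu$ colours, where $\mu$ is chosen in Lemma~\ref{lem:stage}. A \emph{slot} is a pair consisting of a colour and a parity. Let $c_0$ be the first colour of one of the palettes.

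We proceed in stages. At stage $k$, every vertex $y$ of level at most $k$ has a slot $\eta(y)$, whose colour we call the colour of $y$. The vertices $y$ of level less than $k$ are called \emph{variables}, and each has an open set $U_k(y)\subset Q_y$ on which it is \emph{present}. At stage $0$ there are no variables, and $\eta(y)$ is the pair formed by $c_0$ and the parity of $y$.

A \emph{relation} is one of two kinds of tuple: the vertices of an edge or a square of any level, or the \emph{rule} $(y,\Pi(y))$ of a vertex $y$. A relation is \emph{visible} where all its members are present. Its \emph{record} is the tuple of slots of its members, in their geometric order, together with the shape of the cell or the position of $y$, respectively. The two orientations of an edge, horizontal and vertical, count as different shapes.

\begin{definition}
The \emph{data} at a vertex $w$ of level $k$, read at stage $k$, are its position, the slot $\eta(w)$, the tuple $P(w)=(\eta(y))_{y\in\Pi(w)}$, the set $V(w)$ of slots of the variables present at $w$, and the set $\cR(w)$ of records of the relations visible at $w$. The \emph{type} $\tau(w)$ is the array of data at the nine vertices of the block of $w$.
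\end{definition}

There are only finitely many possible types. A slot \emph{varies} at a vertex $z$ if it lies in $V(u)$ for some but not all vertices $u$ of the block of $z$. A colour is \emph{protected} at $z$ if, for some vertex $u$ of that block, it is the colour of
\begin{itemize}
\item $\eta(u)$ or an entry of $P(u)$, or
\item a slot that varies at $z$, or
\item a slot in a record of $\cR(u)$ that also contains a slot varying at $z$.
\end{itemize}
The set of protected colours depends only on $\tau(z)$.

Stage $k+1$ is defined as follows. Each brick of level $k+1$ takes the first colour in its palette that is not protected at its anchor. For $y$ of level $k$, put $U_{k+1}(y)=Q_y$. For $y$ of lower level, obtain $U_{k+1}(y)$ from $U_k(y)$ by deleting all bricks of level $k+1$ that have the colour of $y$. Those that meet $U_k(y)$ are said to \emph{erase} $y$. Finally, for $w$ of level $k+1$, choose periodically a tile containing $w$, and let $\eta(w)$ consist of the colour of the corresponding brick and the parity of $w$. This brick contains the block of $w$.

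In level $k$ coordinates, each $U_k(y)$ is an open union of open cells of the grid $4\Z^2$. It follows that a variable is present, or a relation is visible, on an open cell of level $k$ if and only if this holds at one of its vertices. We use this without further mention.

\begin{lemma}\label{lem:stage}
If $\mu$ is large enough in terms of $\nu$, then every brick has an unprotected colour available, and the following hold at each stage $k$.
\begin{enumerate}
\item The bricks that have erased $y$ are pairwise disjoint and lie in $Q_y$. If a brick of level $k$ erases $y$, then $U_{k-1}(y)$ contains the block of its anchor.
\item Distinct variables present at vertices of a common square of level $k$ have distinct slots.
\item If $w$ has level $k$, then $\eta(w)\notin V(u)$ for all vertices $u$ in the block of $w$.
\item The parents of a variable $y$ are present on $\partial Q_y$, and hence at all vertices of level $k$ within distance $1$ of $\partial Q_y$. If $y$ has level $k-1$, they are present on $Q_y$.
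\end{enumerate}
\end{lemma}

\begin{proof}
The statements are vacuous at stage $0$. Assume them at stage $k$.

We first count the colours protected at a vertex $z$ of level $k$. If a slot varies at $z$, then its variable $y$ is present at one end $u$ of an edge of the block and absent at the other end $w$. So $w$ lies on a side, perpendicular to $uw$, of $Q_y$ or of a brick that erased $y$. Let $j$ be one more than the level of $y$ in the first case, and the level of the brick in the second. The line containing that side belongs to the grid of level $j$ and not to the grid of level $j-1$. Thus $u$ and $w$ determine $j$. At most $\nu$ bricks of level $j$ contain $w$, and at most four squares $Q_y$ with $y$ of level $j-1$ contain $w$ in their closure. Hence the varying slots have at most $24(\nu+4)$ colours.

A variable belongs to at most $13$ relations visible at a given vertex: eight cells, its own rule, and the rules of at most four variables of the next level. Each relation has at most five members. So the number of protected colours is bounded in terms of $\nu$ alone, and we take $\mu$ larger than this bound.

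Now let $\beta$ be a brick of level $k+1$ with anchor $z$ and colour $c$. It lies in the interior of the block of $z$. No slot of colour $c$ varies at $z$. By (2), a variable of colour $c$ is therefore present on all of this block or on none of it. Distinct bricks of the same level and colour are $\lambda\Z^2$-translates, hence disjoint. This proves (1).

If $y$ has level $k$ and $Q_y$ meets $\beta$, then $y$ lies in the block of $z$, so its colour is not $c$. Thus no variable of colour $c$ is present anywhere on $\beta$ at stage $k+1$, which proves (3).

Statement (2) is inherited for two old variables. For two new variables it follows from parity. For a new variable $y$ and an old one with the same slot, it holds because the old one is absent from the block of $y$, by (3) at stage $k$.

For (4), suppose first that $y$ has level $k$. Its parents are present on its block at stage $k$. Their colours are those of $P(y)$, which are protected at the anchor of each brick meeting the closure of $Q_y$. Suppose next that $y$ has lower level and that $\beta$ meets $\partial Q_y$. Since $\partial Q_y$ is a subcomplex of the grid of level $k$, it contains $z$. By (1) and (4), the rule of $y$ is visible at a vertex of the block of $z$. By (2), $\eta(y)\notin V(z)$. So $\eta(y)$ varies at $z$, and the colours of the parents of $y$ are protected there.
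\end{proof}

\subsection*{Subdividing a type}
The \emph{type of a cell} is its shape together with the tuple of types of its vertices. Such an object \emph{occurs} if it is the type of a cell of some level, and that cell \emph{realizes} it.

\begin{lemma}\label{lem:local}
For each position $p$ there is a function $\Theta_p$, defined on the occurring cell types of the appropriate shape, such that
\[ \tau(w)=\Theta_p\big((\tau(y))_{y\in\Pi(w)}\big) \]
for all vertices $w$ of level $k\ge1$ with position $p$. In particular, the type of a cell determines the types of the cells of the next level that lie in it.
\end{lemma}

\begin{proof}
Let $u$ be a vertex in the block of $w$, and let $z$ be a parent of $w$ nearest to $w$. The smallest cell of level $k-1$ containing $u$ lies in the block of $z$. So $\tau(z)$ gives the slots and records present on that cell at stage $k-1$. It also gives the positions, the slots and the tuples $P$ of the vertices of that cell, which are the only new variables that can be present at $u$. The rule of such a vertex $y$ is visible exactly on $Q_y$, by Lemma~\ref{lem:stage}(4). The bricks containing $u$ have anchors within distance $617$ of $w$, hence in $\Pi(w)$, and the types of these anchors give their colours. This information determines the data at $u$, in a way that does not depend on $k$.
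\end{proof}

\begin{lemma}\label{lem:survive}
Let $c$ be a closed cell of level $k$. No brick of level $k+1$ that meets $c$ erases any of the following: a parent of a vertex of $c$; a variable present at some but not all vertices of $c$; a member of a relation visible at some but not all vertices of $c$.
\end{lemma}

\begin{proof}
Such a brick is anchored at a vertex of $c$, whose block contains $c$. The colours of all these variables are protected there, by Lemma~\ref{lem:stage}(2).
\end{proof}

\begin{lemma}\label{lem:nonempty}
There is a square of level $3$ at whose vertices no variable of level $0$ is present.
\end{lemma}

\begin{proof}
The colour $c_0$ is protected at every vertex of level $0$, through $\eta$, and at every vertex of level $1$, through $P$. So no brick of level $1$ or $2$ has colour $c_0$, and neither does any vertex of these levels. Let $z$ be a vertex of level $2$ with both coordinates congruent to $2$ modulo $4$. No slot varies at $z$, so $c_0$ is not protected at $z$. One brick of each orbit is anchored at $z$, and one of these takes the colour $c_0$. Any square of level $3$ in that brick will do.
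\end{proof}

\section{Proof of Theorem~\ref{thm:complex}}\label{sec:complex}

Let $\mathcal A$ be the finite set of occurring vertex types. For an occurring cell type $b$, let $V(b)$ and $\cR(b)$ be the unions of the sets $V(u)$ and $\cR(u)$ over its vertices. Note that $P(u)\subset V(v)$ for any two vertices $u,v$ of $b$, since the parents of $u$ are present on its block.

\begin{definition}
A \emph{cell of $K$} is a pair $(b,x)$, where $b$ is an occurring cell type and $x\colon V(b)\to\mathcal A$ is a function satisfying the following conditions.
\begin{enumerate}
\item[(K1)] For each vertex $u$ of $b$, with position $p$, we have $\tau(u)=\Theta_p(x(P(u)))$.
\item[(K2)] Each record in $\cR(b)$ is satisfied. For a cell with slots $\mathbf a$, this means that $x(\mathbf a)$ occurs as a type of the recorded shape. For a rule with position $p$ and slots $(a,\mathbf a)$, it means that $x(a)=\Theta_p(x(\mathbf a))$.
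\end{enumerate}
Each equation includes the requirement that its right side be defined; $\Theta_p$ is not defined on the empty tuple. The faces of $(b,x)$ are obtained by restriction.
\end{definition}

Thus $K$ is a finite square complex with positions, and a cell is determined by its vertices. It has a square: take the square of Lemma~\ref{lem:nonempty} and put $x(\eta(y))=\tau(y)$ for each variable $y$ present on it.

If $u$ and $v$ are vertices of a cell, then $P(u)$ can be read from $\tau(v)$, and $P(u)\subset V(v)$. So (K1) has the following consequence.
\begin{enumerate}
\item[(K3)] The type of a cell of $K$ is determined by one of its vertices and by the direction in which the cell lies from that vertex.
\end{enumerate}

To define $f$ on a cell $(b,x)$, realize $b$ by a cell $c$ of level $k$. Identify the subdivision of $(b,x)$ with the set of cells $\sigma$ of level $k+1$ in $c$. A variable present at a vertex of $\sigma$ is either \emph{old}, in which case its slot lies in $V(b)$, or it is a vertex $z$ of $c$. The slots $\eta(z)$ are distinct by parity, and they lie outside $V(b)$ by Lemma~\ref{lem:stage}(3). Let $f(\sigma)$ have the type of $\sigma$. Give the slots of old variables their values under $x$, and give $\eta(z)$ the value $\tau(z)$.

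By Lemma~\ref{lem:local}, $f(\sigma)$ does not depend on the realization and satisfies (K1). A relation visible at a vertex of $\sigma$ is of one of three kinds. It may be visible at a vertex of $c$, and then it holds by (K2) for $x$. It may be a face of $c$, and then it holds because $b$ occurs. Or it may be the rule of a vertex of $c$, and then it holds by (K1) for $x$. So $f(\sigma)$ is a cell of $K$. The definition is compatible with faces and preserves positions.

\setcounter{step}{0}
\begin{proof}[Proof of Theorem~\ref{thm:complex}]
There are six steps.

\begin{step}\label{st:npc}
Suppose that two cells $(b,x)$ and $(b,x')$ agree at a vertex $v$ and that $x(a)\ne x'(a)$. Then, in any realization of $b$, the variable in slot $a$ has been erased by a brick containing $v$. Moreover, $K$ is non-positively curved.
\end{step}

The variable $y$ in slot $a$ is present at some vertex $u$ of the cell, but not at $v$. Suppose that $v\in\partial Q_y$. By Lemma~\ref{lem:stage}(4), the parents of $y$ are present at $u$ and at $v$. The rule of $y$ is then visible at $u$, and (K2) determines the value in slot $a$ from the values at $v$, a contradiction. So $v\in Q_y$, and $v$ lies in a brick that erased $y$.

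The links of $K$ are bipartite, so it remains to show that two adjacent edges lie in at most one square. Two such squares have the same type by (K3). If they differ in a slot, then each of their three common vertices lies in a brick that erased its variable $y$. By Lemma~\ref{lem:stage}(1), distinct bricks that erased $y$ are disjoint, hence at distance at least $4$. So one brick contains all three vertices. Being a rectangle, it contains the fourth. Then $y$ is present at no vertex of the square, a contradiction.

\begin{step}\label{st:patch}
Every position-preserving combinatorial map $\Phi\colon[0,\lambda]^2\to K$ equals $f(s)$ for a unique square $s$. Distinct edges of $K$ have distinct images under $f$, as paths.
\end{step}

Let $z$ be a corner of $[0,\lambda]^2$. At each vertex $w$ with $z\in\Pi(w)$, the entry of $P(\Phi(w))$ indexed by $z$ is a slot holding a value. Adjacent vertices give the same slot, since the type of the edge between them occurs, and hence they give the same value $t_z$. The central vertex has all four corners as parents. By (K1) at that vertex, $b=(t_z)$ is an occurring square type. Realize it by a square $c$. By (K1) again, all vertices of $\Phi$ have the same types as the corresponding vertices in the subdivision of $c$.

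Let $a\in V(b)$. We claim that its variable is present on a non-empty connected set of vertices of the subdivision. If the variable was present at only some vertices of $c$, then by Lemma~\ref{lem:survive} this set is the union of the open faces of $c$ that have such a vertex. Otherwise it is the complement in $c$ of bricks from a single $\lambda\Z^2$-orbit, which are small and far apart. This proves the claim, so $\Phi$ assigns a single value $x(a)$ to that variable. Likewise it assigns the value $t_z$ to the variable $z$ throughout $Q_z$.

A relation visible at a vertex of $c$ remains visible at every interior vertex of the subdivision outside the bricks of at most five colours. Such a vertex exists, so $x$ satisfies (K2). The rule of a corner $z$ is visible on $Q_z$, and it says that $x$ satisfies (K1) at $z$. Hence $s=(b,x)$ is a square of $K$ and $\Phi=f(s)$. We have recovered $b$ and $x$ from $\Phi$, so $s$ is unique. In the same way, the path $f(e)$ determines the type of an edge $e$ and the value in each of its slots.

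\begin{step}\label{st:sheet}
If a square $\sigma$ of $K$ contains an edge $\epsilon$ of the path $f(e)$, then $\sigma$ is the square of $f(s)$ along $\epsilon$ for some square $s$ containing $e$. Moreover, $f$ is a local isometry.
\end{step}

Say that $e=(b_e,x)$ is horizontal with an endpoint $v$, and that $\sigma$ lies above $\epsilon$. Realize $b_e$, and let $c'$ be the square above the realizing edge. The parent sets of the four vertices of $c'$ are all contained in one of them, which is the vertex set of a cell $c^*$. These parents are present at $v$, so by (K2) the values that $x$ gives them form an occurring type. Realize that type, and let $c$ be the square placed relative to the realization as $c'$ is placed relative to $c^*$. The vertices $u$ of $c$ have the types $\Theta_p(x(P(u)))$, where $p$ and $P(u)$ are read from $\tau(v)$. By (K1), the bottom edge of $c$ has type $b_e$. Let $b$ be the type of $c$.

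Let $\sigma_0$ be the square of the subdivision of $c$ above $\epsilon$. By (K1) and Lemma~\ref{lem:local}, $\sigma$ has the type of $\sigma_0$. No brick of the new level, and no square $Q_z$ with $z$ a vertex of $c$, has a horizontal side within distance $1$ of a horizontal side line. Together with Lemma~\ref{lem:survive}, this shows that the slots of $\sigma_0$ are those of $\epsilon$ and those of $V(b)\setminus V(b_e)$. Extend $x$ to the latter by the values they have in $\sigma$.

The extension satisfies (K1) by the choice of $b$. A relation visible at a vertex of $c$ is visible at $v$ or, by Lemma~\ref{lem:survive}, on $\sigma_0$. In the first case it holds because $e$ is a cell, and in the second because $\sigma$ is a cell. So $s=(b,x)$ is a square of $K$, and $f(s)$ takes $\sigma_0$ to $\sigma$.

Next we check that $f$ is locally injective. Two distinct edges that leave a vertex of $\Kl$ in the same direction lie in distinct open cells of $K$ with a common vertex. By (K3) these cells have the same type, so they differ in a slot not held at that vertex. By Lemma~\ref{lem:survive} this slot survives throughout the open cells. Hence the two edges have different images. Since links are simple graphs, $f$ embeds links.

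At a vertex of $\Kl$ that is not a vertex of $K$, every horizontal edge spans a square with every vertical edge. So the image of its link is a full subgraph. At a vertex of $K$, suppose that the first edges of $f(e)$ and $f(e')$ span a square $\sigma$. Then $\sigma$ is the corner square of some $f(s)$ with $e\subset s$, and local injectivity gives $e'\subset s$. So this image is full as well, and $f$ is a local isometry. With Step~\ref{st:patch}, this proves (a).

\begin{step}\label{st:fold}
Consider two combinatorial maps of a strip of width one to $K$ that have the same positions, agree on one side $L$, and differ on some transverse edge. Lift positions to the plane, and suppose that $L$ does not lie in a side line. Then $L$ lies in a side of a single brick, and the strip is on the outer side of that brick.
\end{step}

Say that $L$ is horizontal and the strip lies above it. Let the transverse edges at $w\in L$ differ. By (K3) they have the same type, so they differ in a slot $a$. Let $w'$ be a neighbour of $w$ in $L$. The two squares over $ww'$ also have the same type. Realize it by a square $ww'u'u$ of level $k$.

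By Step~\ref{st:npc}, the variable $y$ in slot $a$ was erased by a brick $\beta$ that contains $w$ but not $u$. So $w$ lies on the top side of $\beta$. The sides of bricks of lower level lie on side lines, hence $\beta$ has level $k$. By Lemma~\ref{lem:stage}(1), $y$ is present at $u'$, and it is present at $w'$ unless $w'\in\beta$. The two squares differ in slot $a$ and agree at $w'$. Therefore $w'\in\beta$, and the transverse edges at $w'$ differ in slot $a$ too. The colour of $a$ determines $\beta$ up to translation by $\lambda\Z^2$, so induction along $L$ completes the step.

\begin{step}
Property (b) holds.
\end{step}

Let $\Phi\colon\R^2\to K$ be a combinatorial immersion. After possibly exchanging the axes, its positions lift to a map $(m,n)\mapsto(i(m),j(n))$, where $i,j\colon\Z\to\Z$ change by $\pm1$ at each step. Say that $i$ \emph{folds} at $m$ if $i(m-1)=i(m+1)$, and similarly for $j$. We claim that folds occur only at values in $\lambda\Z$.

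Suppose that $i$ folds at $m$ and $i(m)\notin\lambda\Z$. The two strips along the line $\{m\}\times\R$ differ, because $\Phi$ is an immersion. By Step~\ref{st:fold}, the range of $j$ is an interval $[j_0,j_1]$ of length at most $32$. The function $j$ folds at both $j_0$ and $j_1$, and at least one of these is not in $\lambda\Z$. So the range of $i$ is also an interval $[i_0,i_1]$ of length at most $32$.

Apply Step~\ref{st:fold} at each of the four extreme values. Each side of the rectangle $[i_0,i_1]\times[j_0,j_1]$ lies either in a side line, or in a side of a brick that lies on the far side of it from the rectangle. At most one vertical side and at most one horizontal side lie in side lines. Of the four sets so obtained, opposite ones are disjoint and consecutive ones meet at a corner of the rectangle. This contradicts Lemma~\ref{lem:wall} and proves the claim.

The preimages of the side lines therefore cut $\R^2$ into $\lambda\times\lambda$ squares. After a reflection, $\Phi$ preserves positions on each of them. By Step~\ref{st:patch} each is $f(s)$ for a unique $s$, and the squares $s$ obtained from neighbours share the corresponding edge. They define a combinatorial map $\Phi'$ with $\Phi=f\circ\Phi'$. It is an immersion because $\Phi$ is.

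\begin{step}
Property (c) holds with $D=4\lambda$.
\end{step}

Let $Z\subset E$ be the nearest-point projection of $E'$ to $E$. We use the following standard facts about convex subcomplexes of a $\CAT(0)$ cube complex; see~\cite[Section 2]{Hu17}. The subcomplex $Z$ is convex, and the hyperplanes crossing both $E$ and $E'$ are those crossing $Z$. If $E$ meets $E'$, then $Z=E\cap E'$. If not, there is a subcomplex $Z\times[0,1]$ with $Z\times\{0\}=Z$ and with $Z\times\{1\}$ disjoint from $E$. A geodesic of $E$ projects to a geodesic of $Z$, so it suffices to show that $Z$ has combinatorial diameter at most $4\lambda$.

Suppose first that $E$ and $E'$ are disjoint. A non-trivial geodesic $L$ in $Z$ is a side of a strip that leaves $E$. Say that $L$ is horizontal. By Step~\ref{st:sheet}, its positions do not lie in a horizontal side line. So $E$ contains a second strip along $L$ with the same positions. By Step~\ref{st:fold}, the positions of $L$ lie in an interval of length at most $32$. A horizontal geodesic in the subdivision $E$ can reverse direction only at multiples of $\lambda$. Hence $L$ has length at most $64$.

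Suppose now that $Z=E\cap E'$. An edge path in $Z$ gives two paths $\omega,\omega'$ in $\Kl$ with $f\omega=f\omega'$. Their initial vertices $w,w'$ are distinct, since the elevations are. Let $(b,x)$ and $(b',x')$ be the smallest cells of $K$ containing $w$ and $w'$. These vertices have the same position, so they occupy the same place in their cells.

The vertex $f(w)=f(w')$ stores the type of a vertex of $b$ nearest to $w$. By Lemma~\ref{lem:survive}, it also stores the values in the slots $P(u)$ for all vertices $u$ of $b$. So $b=b'$ by (K1). Thus $x(a)\neq x'(a)$ for some slot $a$, whose variable must be erased by a brick $\beta$ of the new level containing $w$. Let $z$ and $z'$ be the vertices of the two cells that correspond to the anchor of $\beta$. The slot $a$ does not vary at the anchor. Hence every cell containing $z$ has the value $x(a)$ in slot $a$, and every cell containing $z'$ has the value $x'(a)$.

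As long as the positions stay in $\beta$, the next vertices of $\omega$ and $\omega'$ lie in the open stars of $z$ and $z'$. They have the same image, so slot $a$ is erased there by a brick of the same colour, which can only be $\beta$. By induction $\omega$ stays in the open star of $z$. So $Z$ lies in the subdivided star of one vertex, and its diameter is at most $4\lambda$.
\end{proof}

\end{document}
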